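\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\sq}{\mathsf q}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Quantum cluster algebras are wrapped Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the wrapped Fukaya category of a cluster variety over its whole torus of $B$-fields. The totally positive locus split-generates, and its wrapped Floer cohomology is the quantum cluster algebra of the Langlands dual seed. This holds for a class of seeds of really full rank which includes the braid varieties of every simple group. For trivial $B$-field and sink-recurrent seeds, the resulting mirror symmetry is a theorem of Hu and Shende. We use their comparison of Liouville forms to treat Zariski open subsets as Liouville manifolds, and glue these by a Mayer--Vietoris sequence.
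\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a lattice of rank $r$, with dual $M$. A \emph{seed} $s$ consists of $e_1,\dots,e_\ell\in N$ and $v_1,\dots,v_\ell\in M$, each list extending to a basis, such that $b_{jk}=\langle e_j,v_k\rangle$ is skew-symmetrizable. (These are the seeds of really full rank, with frozen variables inverted.) \emph{Mutation} at $k$ negates $e_k,v_k$, and for $j\ne k$ adds $[-b_{jk}]_+e_k$ to $e_j$ and $[b_{kj}]_+v_k$ to $v_j$. It is an involution up to isomorphism. \emph{Freezing} a set $I$ of indices discards the corresponding vectors, giving a seed $s_I$.

Put $T=\Spec\C[M]$. Let $T_k$ be a second copy of $T$, identified with it birationally by
\begin{equation}\label{eq:mut}
x'^{\,m}=x^m(1+x^{v_k})^{-\langle e_k,m\rangle}.
\end{equation}
The \emph{cluster variety} is $U=U(s)=\Spec\bigl(\cO(T)\cap\bigcap_k\cO(T_k)\bigr)$. It is unchanged by mutation at $k$, with $T_k$ taking the place of $T$ \cite{BFZ}. The \emph{positive locus} $L\cong\R^r$ is the set of positive real points of $T$.

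The quiver of $s$ has an arrow $j\to k$ when $b_{jk}>0$. Nonempty disjoint sets $I,J$ are \emph{separated} if each $i\in I$ is joined to each $j\in J$ by an arrow lying on no bi-infinite directed path. The \emph{recurrent} seeds form the smallest class which contains the seeds without arrows, is closed under mutation, and contains $s$ whenever it contains $s_I,s_J,s_{I\cup J}$ for some separated $I,J$. It includes the acyclic seeds, the Louise seeds of \cite{LS}, and the sink-recurrent seeds of \cite{GLS}. For a recurrent seed, $U$ is a smooth affine variety. We give it the Stein Liouville form of an embedding defined over $\R$, and grade it by the form $\mathrm{vol}=\bigwedge d\log x_a$.

Let $\Xi$ be the lattice of integral skew forms $\beta$ on $N$ with $\beta(\cdot,e_k)=\delta_kv_k$ for some $\delta_k\in\Z$. Call $\beta$ \emph{positive} if all $\delta_k>0$; such forms exist. Put $\Gamma=\Xi^\vee$ and $\Lambda=\C[\frac12\Gamma]$. For $n,n'\in N$, write $n\wedge n'\in\Gamma$ for the functional $\beta\mapsto\beta(n,n')$. The \emph{quantum torus} $\cT$ has $\Lambda$-basis $z^n$, $n\in N$, with
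\[
z^nz^{n'}=q^{\frac12n\wedge n'}z^{n+n'}.
\]
A second copy $\cT_k$ is embedded in the skew field of $\cT$ by
\begin{equation}\label{eq:qmut}
z'^{\,n}=z^n\quad\text{if }\langle n,v_k\rangle=0,\qquad
z'^{\,n}=z^n+z^{n+e_k}\quad\text{if }\langle n,v_k\rangle=1.
\end{equation}
We set $R_k=\cT\cap\cT_k$ and $R(s)=\cT\cap\bigcap_kR_k$. This is the quantum upper cluster algebra of the Langlands dual seed $(M;-v_k,e_k)$, with all of its quantization parameters. Each quantization in the sense of Berenstein and Zelevinsky \cite{BZ} comes from a positive $\beta$.

We will see that $H^2(U;\Z)=\Xi$, so there is a tautological class $\mathbf b\in H^2(U;\Gamma)$. Weighting each holomorphic curve $u$ by $q^{\langle\mathbf b,u\rangle}$ defines Floer theory over $\Lambda$. A homomorphism from $\Lambda$ to a field $\K$ specifies a \emph{$B$-field}, and we write $\Fuk(U;\K)$ for the wrapped Fukaya category twisted by it.

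Mirror symmetry for cluster varieties has so far been established with trivial $B$-field: for truncated varieties by Gammage and Le \cite{GL}, in the acyclic case by Hlavinka \cite{Hl}, and for all sink-recurrent seeds of full rank by Hu and Shende \cite{HS2}. A $B$-field is expected to make the mirror noncommutative; see \cite{KS} and, for a picture in terms of branes on cluster varieties, \cite{Br}. This is classical for tori, and Etg\"u and Lekili \cite{EL} carried out the computation for four-dimensional plumbings. Our main result is:

\begin{theorem}\label{thm:main}
Let $s$ be a recurrent seed.
\begin{enumerate}
\item The algebra $HW^*(L,L;\Lambda)$ is concentrated in degree zero and isomorphic to $R(s)$.
\item For every homomorphism $\Lambda\to\K$ to a field, $L$ split-generates, and
\[
\Perf\Fuk(U;\K)\simeq\Perf\bigl(R(s)\otimes_\Lambda\K\bigr),\qquad SH^*(U;\K)\cong HH^*\bigl(R(s)\otimes_\Lambda\K\bigr).
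\]
\end{enumerate}
\end{theorem}

The parameters may be generic, roots of unity, or elements of a Novikov field. At $q=1$ and for sink-recurrent $s$ we recover the really full rank case of \cite{HS2}. We do not treat the other full rank seeds of that paper, whose mirrors are stacks. The twisted statement is not a formal consequence of the untwisted one, since an object which vanishes for one $B$-field need not vanish for another. For generic parameters the mirror has no points (Section~\ref{sec:cor}), so it cannot be recognized from Lagrangian tori.

Like \cite{HS2}, and like \cite{Pa,Va2} for surfaces, we argue by descent. Open immersions of affine varieties do not usually give exact embeddings of their Stein completions, so we first change the symplectic form. Call a nondegenerate real bilinear form $W$ on $N_\R$ \emph{admissible} if
\[
W(\xi,\xi)\ge0,\qquad W(\cdot,e_k)=-W(e_k,\cdot)=\delta_kv_k\quad\text{with }\delta_k>0.
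\]
For example, add to a positive $\beta$ the sum of the squares of a basis of $\{e_1,\dots,e_\ell\}^\perp$. Admissibility survives mutation and freezing. In coordinates $\log x_a=\varrho_a+i\theta_a$ on $T$, put $\omega=\sum W_{ab}\,d\varrho_a\wedge d\theta_b$. We call a function or form \emph{odd} if complex conjugation negates it.

\begin{theorem}\label{thm:liouville}
For a recurrent seed, $\omega$ extends to an exact symplectic form on $U$. For any odd primitive $\alpha$, there are an odd function $h$ and a diffeomorphism $\Phi$, isotopic to the identity through maps commuting with conjugation, such that $\Phi^*\alpha=\lambda_{St}+dh$. Here $\lambda_{St}$ is the Stein form.
\end{theorem}

This is an application of the criterion of Hu and Shende \cite[Theorem 1.4]{HS1}; a comparison with the affine Liouville structure also appears in \cite{HS2}. The varieties $U_I=U(s_I)$ are Zariski open in $U$. Theorem~\ref{thm:liouville} makes them completely embedded Liouville manifolds, in the sense studied by Groman and Varolgunes \cite{GV}. We have no control over their ends, and need none.

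\begin{theorem}\label{thm:MV}
Suppose $I,J$ are separated and $s_I,s_J,s_{I\cup J}$ are recurrent. Let $F$ be either $SH$ or $HW(L,L)$, with twisted coefficients. Then restriction fits into a long exact sequence
\[
\cdots\to F^*(U)\to F^*(U_I)\oplus F^*(U_J)\to F^*(U_{I\cup J})\to F^{*+1}(U)\to\cdots.
\]
\end{theorem}

Theorems~\ref{thm:liouville} and~\ref{thm:MV} are proved in Sections~\ref{sec:liouville} and~\ref{sec:MV}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}. Here is a consequence, which requires no hypothesis on the Maslov class.

\begin{corollary}\label{cor:lag}
Let $s$ be recurrent with $\ell\ge1$, and let $\beta\in H^2(U;\Z)$ be positive. Then $\beta$ is nonzero in $H^2(K;\mathbb Q)$ for every closed exact oriented spin Lagrangian $K\subset U$.
\end{corollary}

\subsection*{AI Statement}
This article was written by an AI system. It has not been refereed or formalized.

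\section{Restriction to open subsets}\label{sec:floer}

We use the following results. Most are stated in the literature without a $B$-field. The weight of a curve is constant in families and multiplicative under breaking, so their proofs apply unchanged to twisted coefficients; compare \cite{Ri,EL}.

\begin{itemize}
\item[(F1)] \cite{Vi,AS,Ri} Let $K'\subset K$ be Liouville domains whose forms vanish on $L$ and differ by $df$, with $f|_L=0$. There are unital restriction homomorphisms on $SH^*$ and on $HW^*(L,L)$. They compose, preserve the homology classes of orbits and chords, commute with the closed-open map $SH^*\to HW^*$, and are isomorphisms if $K\setminus K'$ is a collar.
\item[(F2)] \cite{A11} For a torus $Q$, the wrapped Floer cohomology of a fiber of $T^*Q$ is the group algebra of $H_1(Q)$, twisted by the $B$-field. Suppose $K'=D^*Q$ meets $L$ in a fiber. Then restriction to $K'$ is computed by curves with boundary on $Q$, and commutes up to sign with the open-closed maps $\OC$. Without twisting, $HW^0(L,L)$ acts on the one-dimensional Floer cohomology of $L$ with $(Q,\chi)$ by restricting and then evaluating at the local system $\chi$.
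\item[(F3)] \cite{A10,Gan} Over a field, suppose $\OC:HH_r(CW^*(L,L))\to SH^0$ hits the unit. Then $L$ split-generates, and $\OC$ and the closed-open map $SH^*\to HH^*(CW^*(L,L))$ are isomorphisms.
\item[(F4)] \cite{CDGG,GPS} The hypothesis of (F3) holds if $L$ is the only cocore of a Weinstein structure. Floer complexes of product Lagrangians are tensor products, compatibly with composition.
\end{itemize}

Let $(X,\lambda)$ be a Liouville manifold of finite type, and $L$ a properly embedded contractible Lagrangian with $\lambda|_L=0$. The action of an orbit or chord $y$ is $-\int y^*\lambda+\int H\,dt$. It is raised by the differential, and by continuation along increasing homotopies.

For a compact $K\subset X$, consider Hamiltonians $H$ which are negative on $K$, equal a constant greater than $1$ outside a compact set, and have nondegenerate orbits (or chords) in action $\le1$. Let $C(H)$ be the Floer complex on the finitely many generators of action $<1$, and put
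\[
F(K)=\varinjlim_H H^*C(H).
\]
An inclusion $K'\subset K$ induces $F(K)\to F(K')$. Call an open set $O\supset L$ \emph{complete} if $(O,\lambda+df)$ is a Liouville manifold of finite type for some $f\in C^\infty(O)$ vanishing on $L$.

\begin{lemma}\label{lem:pro}
If $O$ is complete, the system of groups $F(K)$, for compact $K\subset O$, is pro-isomorphic to the constant system $SH^*(O)$, respectively $HW^*(L,L)$ computed in $O$. For nested complete sets, the induced map is the restriction of \textup{(F1)}.
\end{lemma}

\begin{proof}
Adding $df$ changes no action. Let $K$ be a Liouville domain completing to $O$, with radial coordinate $t$. Take $H$ small and negative on $K$, of slope $\sigma$ for $1\le t\le t_0$, and constant further out, with the corners rounded. Suppose $\sigma$ is at distance $\eta>0$ from the Reeb periods. The generators near $t=t_0$ have action at least $t_0\eta-\sigma$, up to a small error, and this exceeds $1$ for large $t_0$. The remaining generators are those of the linear Hamiltonian of slope $\sigma$. Curves between them stay near $K$ by \cite[Lemma 7.2]{AS}. These Hamiltonians are cofinal, so $F(K)$ is the invariant of $O$. For nested domains, continuation followed by truncation of action is Viterbo's definition of restriction. Finally, the domains $K$ exhaust $O$, and the maps between them are isomorphisms.
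\end{proof}

We write $F(O)$ for this ring. By interleaving domains, as in \cite{HS1}, it is independent of $f$. We abbreviate the open string version to $HW^*(O)$.

\section{Localization of cluster algebras}

Grade $\cT$ by $\langle n,v_k\rangle$. By \eqref{eq:qmut}, $R_k$ agrees with $\cT$ in degrees $\le0$ and with $\cT_k$ in degrees $\ge0$. In each positive degree it is obtained from $\cT$ by multiplying by a polynomial in $z^{e_k}$ whose extreme coefficients are units. So $\cT/R_k$ is a free $\Lambda$-module, and its formation commutes with base change.

Choose monomials $X_i=z^{n_i}$ with $\langle n_i,v_j\rangle=-1$ for $j=i$ and $0$ otherwise, and put $X_I=\prod_{i\in I}X_i$. Let
\[
X_k'=z^n+z^{n+e_k},\qquad n=-n_k+\textstyle\sum_j[b_{kj}]_+n_j.
\]
Both $X_k$ and $X_k'$ lie in $R=R(s)$. The product $X_kX_k'$ is a sum of two terms, which up to invertible monomials are $\prod_jX_j^{[b_{kj}]_+}$ and $\prod_jX_j^{[-b_{kj}]_+}$. Write $R_I=R(s_I)$. When we mutate or freeze, we keep the ring $\Lambda$ of the original seed. The argument for part (2) below adapts one of Muller \cite{Mu}.

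\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item $R_I$ is the two-sided Ore localization $R[X_I^{-1}]$.
\item If $I,J$ are separated, then $0\to R\to R_I\oplus R_J\to R_{I\cup J}\to0$ is exact.
\item If $s'$ is the mutation of $s$ at $k$, then $R(s)=R(s')$ inside $\cT_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $k\notin I$, the element $X_I$ is a unit of $R_k$. For $k\in I$, multiplication on either side by a large power of $X_I$ moves any element of $\cT$ into $R_k$. So each element of $R_I$ is both a left and a right fraction.

(2) Clearly $R_I\cap R_J=R$. By (1), surjectivity follows if $X_I^aR+X_J^aR=R$ for all $a$. Suppose the quotient right module is nonzero. Among the nonzero classes $g$ of monomials in the $X_i$, choose one for which $Z=\{i:gX_i=0\}$ is maximal. The $X_i$ commute up to scalars, so by maximality no monomial in the variables outside $Z$ kills $g$. Hence $Z$ meets both $I$ and $J$. For $k\in Z$ we have $gX_kX_k'=0$, so one of the two terms of $X_kX'_k$ kills $g$ exactly when the other does. Thus $k$ has an incoming arrow from $Z$ if and only if it has an outgoing arrow to $Z$. An arrow between $Z\cap I$ and $Z\cap J$ then extends to a bi-infinite path, a contradiction.

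(3) For one parameter this is \cite[Theorem 5.1]{BZ}. An element of $R(s)$ lies in $R(s')$ if its images in certain free $\Lambda$-modules vanish. They vanish after each specialization $\Lambda\to\C[q^{\pm1/2}]$ given by a positive $\beta$, and these specializations are jointly injective. The opposite inclusion follows by symmetry.
\end{proof}

The proofs of (1) and (2) also apply to the commutative algebra $\cO(U)$. Choose $m_i\in M$ dual to the $e_j$, and put $x_i=x^{m_i}$ and $x_I=\prod_{i\in I}x_i$. Then $U_I=\{x_I\ne0\}$, and $U=U_I\cup U_J$ for separated $I,J$. In particular $T$ and $T_k$ are open in $U$. Write $U_{(k)}\supset T\cup T_k$ for the open set obtained by freezing every index but $k$.

If there are no arrows, the $m_k$ and $v_k$ extend to a basis of $M$ whose other elements annihilate all $e_j$. This gives
\begin{equation}\label{eq:product}
U\cong S^\ell\times(\C^*)^{r-2\ell},\qquad S=\{xy=1+w\}\subset\C^2\times\C^*,\qquad w_k=x^{v_k}.
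\end{equation}
By induction, for any recurrent seed, $U$ is smooth of finite type and $L$ is closed in $U$. So $L$ is a component of $U(\R)$.

\begin{lemma}\label{lem:H2}
For a recurrent seed, $\mathrm{vol}$ extends to a nowhere vanishing form on $U$. Restriction to $T$ identifies $H^2(U;\Z)$ with $\Xi$, and is injective on $H^1(U;\Z)$ and $H^2(U;\R)$.
\end{lemma}

\begin{proof}
The open set $U^\circ=T\cup\bigcup_kT_k$ has the same functions as the smooth affine variety $U$. Its complement therefore has complex codimension at least two, and does not affect $H^1$ or $H^2$. The form $\mathrm{vol}$ is preserved by \eqref{eq:mut}, so it extends without zeros.

The set $U^\circ\setminus T$ is the disjoint union of the connected divisors $E_k=\{x^{v_k}=-1\}\subset T_k$. Consider the Gysin sequence
\[
0\to H^1(U^\circ)\to H^1(T)\to\bigoplus_k H^0(E_k)\to H^2(U^\circ)\to H^2(T)\to\bigoplus_kH^1(E_k).
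\]
The map from $H^1(T)=M$ is $m\mapsto(\langle e_k,m\rangle)_k$, which is onto. By \eqref{eq:mut}, the residue of $\beta\in H^2(T)$ along $E_k$ is, up to sign, the class of $\beta(\cdot,e_k)$ in $H^1(E_k)=M/\Z v_k$.
\end{proof}

\section{Proof of Theorem \ref{thm:liouville}}\label{sec:liouville}

We recall the case of \cite[Theorem 1.4]{HS1} that we need. Let $X$ be a closed complex submanifold of affine space, with complex structure $\mathsf J$. Put $\varphi=1+\frac14|z|^2$ and $\lambda_{St}=-d\varphi\circ\mathsf J$. Suppose $d\alpha$ is symplectic, $d\alpha(\xi,\mathsf J\xi)\ge0$ for all $\xi$, and $\|(d\alpha)^{-1}\|\le C\varphi$ in the Euclidean metric. Then $\Phi^*\alpha=\lambda_{St}+dh$ for some diffeomorphism $\Phi$ isotopic to the identity.

The skew part of $W$ contributes to $\omega$ the imaginary part of a holomorphic form $\Omega$. Since $W(\cdot,e_k)$ is proportional to $v_k$, the substitution \eqref{eq:mut} preserves $\Omega$, which therefore extends to $U$. The symmetric part of $W$ involves only characters annihilating the $e_k$, which are units on $U$. It contributes a semipositive $(1,1)$-form. So $\omega$ extends to $U$, with $\omega(\xi,\mathsf J\xi)\ge0$. Its top power is a nonzero constant times $\mathrm{vol}\wedge\overline{\mathrm{vol}}$, so it is symplectic. It is exact on $T$, hence on $U$ by Lemma~\ref{lem:H2}, and averaging makes a primitive odd.

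It remains to find an embedding for which the growth condition holds.

\begin{lemma}\label{lem:rees}
There is a rational polytope $P\subset M_\R$, containing $0$ in its interior, with the following property. If $V_j\subset\cO(U)$ is the space of functions with Newton polytope in $jP$, then $V_j=V_1^j$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Resolve a projective closure of $U$ to get $Y\supset U$ with simple normal crossing boundary $D$. The hyperplane at infinity pulls back to a base point free effective divisor $A$ with support $D$. On any model, $\mathrm{vol}$ has at most simple poles, and the divisors along which it has a pole are the toric valuations of $T$. These are centered outside $U$. After more blowups, we may assume that the toric valuations $\nu_i\in N$ occurring in $D$ positively span $N_\R$.

The divisor $E=\operatorname{div}(\mathrm{vol})+D$ is effective, and its support consists of the other components of $D$. Let $a_i>0$ be the multiplicity of $\nu_i$ in $A$, and set $P=\{m:\langle\nu_i,m\rangle\ge-a_i\text{ for all }i\}$. Since $P$ is bounded, the poles of elements of $V_j$ along $E$ have order $O(j)$. Hence $V_j=H^0(Y,j(A+cE))$ for a large integer $c$, independent of $j$. For a general $A'\in|A|$,
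\[
\tfrac1c(A+cE)\sim_{\mathbb Q}K_Y+(D-\tfrac1cA)+\tfrac2cA',
\]
and the boundary on the right is Kawamata log terminal. The log canonical ring of such a projective pair is finitely generated \cite[Corollary 1.1.2]{BCHM}. So $\bigoplus V_j$ is finitely generated, and we replace $P$ by a suitable multiple.
\end{proof}

Embed $U$ by a real basis of $V_1$. Write $C_{ab}=\{\varrho_a,\theta_b\}$ for the Poisson brackets of $\omega$, and $D_a=x_a\partial/\partial x_a$. For $f,g\in V_1$,
\[
\{f,g\}=i\sum(C_{ab}-C_{ba})D_af\,D_bg,\qquad
\{f,\bar g\}=-i\sum(C_{ab}+C_{ba})D_af\,\overline{D_bg}.
\]
Both brackets are smooth on $U$. The first is a Laurent polynomial, so it is regular on $U$ and lies in $V_2=V_1^2$. The matrix $C+C^t$ is semidefinite, because $W+W^t$ is. So the second is $\pm i\sum_jD'_jf\,\overline{D'_jg}$ for certain linear combinations $D_j'$ of the $D_a$. Taking $g=f$ shows that $D'_jf$ is locally bounded on $U$, hence lies in $V_1$. All brackets of coordinates and their conjugates are thus $O(\varphi)$, and the criterion applies.

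The map $\Phi$ of \cite{HS1} is a composite of Moser flows, for paths of forms of the shape $c\alpha+\rho(\varphi)\lambda_{St}$. These forms are odd, so the flows commute with conjugation, and $h$ may be taken odd. For the same reason, the Moser argument of \cite{EG} identifies the Stein forms of any two conjugation invariant exhausting functions equivariantly. \qed

\medskip
In particular $\Phi(L)=L$, and $U_I\subset U$ is complete whenever $s_I$ is recurrent. The chart $(T,\omega)$ is the cotangent bundle of a torus, with $L$ a fiber. Our grading restricts to its standard grading: on $T$, the form $\omega$ can be joined to a Kähler form through translation invariant forms taming $\mathsf J$. By Lemma~\ref{lem:H2}, this property characterizes the grading.

\section{Proof of Theorem \ref{thm:MV}}\label{sec:MV}

The argument is that of Varolgunes \cite{Va}, with truncation of action in place of Novikov completion. The new point is the barrier. Since $x_I$ and $x_J$ have no common zero, there is a continuous function
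\[
\mu=\log|x_I|-\log|x_J|:U\to[-\infty,\infty],\qquad U_I=\{\mu>-\infty\},\quad U_J=\{\mu<\infty\}.
\]
Write $x_I/x_J=x^m$, and solve $W(\cdot,\xi)=m$. For $k\notin I\cup J$ we have $\delta_k\langle\xi,v_k\rangle=-\langle e_k,m\rangle=0$. Let $G\subset T$ be the compact torus on which $x^{v_k}=1$ for all such $k$. It acts on $U_{I\cup J}$ preserving $\mu$, and the Hamiltonian flow of $\mu$ is its one-parameter subgroup in the direction $\pm\xi$.

Let $K\subset U$ be compact, with $K\cap\{|\mu|\le2\}$ invariant under $G$. For $\tau\ge3$ put
\[
K_I=K\cap\{\mu\ge-\tau\},\qquad K_J=K\cap\{\mu\le\tau\}.
\]
Choose a cofinal sequence of Hamiltonians $H$ for $K$. By averaging, we may take them $G$-invariant on $\{|\mu|\le1\}$. Choose also increasing sequences of compactly supported functions $P_I,P_J\ge0$ such that:
\begin{itemize}
\item $P_I$ vanishes on $\{\mu\ge-\tau\}$ and tends to infinity on $K\setminus K_I$;
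\item $P_J$ vanishes on $\{\mu\le\tau\}$ and tends to infinity on $K\setminus K_J$;
\item each vanishes to infinite order on its zero set.
\end{itemize}
Then $H+P_I$, $H+P_J$ and $H+P_I+P_J$ are cofinal for $K_I$, $K_J$ and $K_I\cap K_J$. Perturb $H$ to make all four Hamiltonians nondegenerate in action $\le1$, keeping $|\{H,\mu\}|<1$ on $\{|\mu|\le1\}$. No trajectory of any of them crosses this region in time one. So every generator misses the support of $P_I$ or the support of $P_J$.

Monotone homotopies give a homotopy commutative square
\[
\begin{array}{ccc}
C(H)&\longrightarrow&C(H+P_I)\\
\downarrow&&\downarrow\\
C(H+P_J)&\longrightarrow&C(H+P_I+P_J).
\end{array}
\]
Filter its total complex by action. The associated graded differential counts only constant solutions, which have weight $1$. A horizontal map has a constant solution exactly at the generators along which $P_I$ vanishes, and a vertical map at those along which $P_J$ vanishes. So the associated graded complex is a sum of squares of identity maps, for generators on which both functions vanish, and of single identity maps, for the rest. It is acyclic, and hence so is the total complex.

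Such squares are joined by cubes of monotone continuation maps \cite[\S3]{Va}. In the limit we obtain a long exact sequence
\[
\cdots\to F^*(K)\to F^*(K_I)\oplus F^*(K_J)\to F^*(K_I\cap K_J)\to\cdots,
\]
natural in $(K,\tau)$. As $K$ and $\tau$ grow, the four sets become cofinal among the compact subsets of $U$, $U_I$, $U_J$ and $U_{I\cup J}$. This gives an exact sequence of pro-modules, whose terms are constant by Lemma~\ref{lem:pro}. Modules embed exactly and fully faithfully into pro-modules, and the theorem follows. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Every seed met in unwinding the recurrence of $s$ arises from $s$ by mutations and freezings. For all of them we use the restrictions of the same $\omega$, $\alpha$ and $\mathbf b$. We write $\propto$ for equality up to a unit of the coefficient ring.

\subsection{The basic surface}
Consider $S=\{xy=1+w\}$, with
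\[
\omega_S=d\log|w|\wedge d\arg x-d\log|x|\wedge d\arg w.
\]
Twist by a generator of $H^2(S;\Z)$, over $\Lambda_0=\C[\sq^{\pm1}]$. The choice of odd primitive is immaterial, since the flow $(e^tx,e^{-t}y,w)$ changes it by multiples of the generator $d\arg w$ of $H^1(S;\R)$.

The two charts are $T=\{x\ne0\}$, with coordinates $(x,w)$, and $T'=\{y\ne0\}$, with coordinates $(1/y,w)$. In each, let $e$ and $f$ be the loops in the first and second coordinates.

\begin{lemma}\label{lem:S}
There is a sign $\varepsilon$ with the following property. Let $b,a\in HW^0(T)$ and $b',a'\in HW^0(T')$ be generators in the classes $\varepsilon e,\varepsilon f$. Then $HW^*(S)$ injects into $HW^0(T)$. Its image is generated by $b^{\pm1}$, $a^{-1}$ and $a(1+cb)$, for some $c\in\Lambda_0^\times$. Restriction to $T'$ sends $b$ and $a(1+cb)$ to unit multiples of $b'$ and $a'$.
\end{lemma}

\begin{proof}
The function $|x|^2+|y|^2+(\log|w|)^2$ is exhausting and strictly plurisubharmonic. Its critical set consists of the point $x=y=0$ and one circle, and it presents $S$ as the self-plumbing of $T^*S^2$. The locus $L$ is the unstable disk at one point of the circle, so it is the cocore.

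By \cite{EL}, $CW^*(L,L)$ is then the derived multiplicative preprojective algebra of a loop. This is obtained from the free algebra on $p,p'$ by imposing $1+pp'=\kappa(1+p'p)$ and inverting $u=1+pp'$, both in the derived sense. Here $\kappa=\pm\sq^{\pm1}$ is the bulk parameter. The relation is a filtered deformation of the Koszul relation of a quantum plane, and $u$ is a normal element. So the cohomology is the underived algebra $A$. It is a domain, with basis consisting of the $u^jp^i$ and $u^jp'^{\,i}$.

At $\sq=1$ the algebra is commutative and concentrated in degree zero \cite{ASy}, so $\kappa(1)=1$. The unit $u$ of the domain $A$ is homogeneous, for both the cohomological grading and the grading by $H_1(S)=\Z$. Its $H_1$-degree is zero, since at $\sq=1$ the function $u$ has the single critical value $1$. As $pp'=u-1$, the elements $p,p'$ are homogeneous too, and $A$ lies in cohomological degree zero.

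Take $\varepsilon=1$ for the moment. Restriction to $T$ respects $H_1(S)$-degree, so it has the form
\[
u\mapsto c_0b^j,\qquad p\mapsto a^ig_1(b),\qquad p'\mapsto g_2(b)a^{-i},\qquad c_0\in\Lambda_0^\times.
\]
At $\sq=1$, distinct local systems on the exact torus in $T$ give nonisomorphic objects. Since $L$ generates, (F2) shows that they give distinct characters of $A$. So the map on spectra is injective, hence birational, and $|i|=|j|=1$. Now $g_1g_2$ is a binomial of degree one in $b^{\pm1}$ with unit coefficients, which is irreducible. Thus one of $g_1,g_2$ is a unit and the other is such a binomial. In particular restriction is injective. The same holds for $T'$.

It follows that in the skew field of $A$,
\[
b'\propto b^{\eta},\qquad a'\propto a\,h(b),\qquad h(b)=b^{t}(1+cb)^{t'},
\]
with $\eta=\pm1$, $t\in\Z$ and $t'\in\{0,\pm1\}$. These exponents can be read off at $\sq=1$, where we determine them by symmetry. The maps
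\[
(x,y,w)\mapsto(xw,\,y/w,\,w),\qquad (x,y,w)\mapsto(\bar x,\,\bar y/\bar w,\,1/\bar w)
\]
preserve $\omega_S$, $L$, the grading and both charts, and commute with conjugation. We may make them exact by the flow above. So they act on $A$ compatibly with both restrictions.

The first acts on the homology of each chart by $e\mapsto e$, $f\mapsto f+e$. Hence $b\,h(c'b)\propto b^\eta h(b)$ for some constant $c'$, and $\eta=1$. The second negates $e$, fixes $f$ in $T$, and sends $f$ to $f-e$ in $T'$. Hence $h(c''/b)\propto b^{-1}h(b)$. Comparing orders at $b=0$ gives $2t+t'=1$.

If $(t,t')=(0,1)$, the two charts invert different generators and we have the stated formulas. If $(t,t')=(1,-1)$, then $a'^{-1}\propto a^{-1}(1+c_1b^{-1})$ for a unit $c_1$, and we have them with $\varepsilon=-1$.
\end{proof}

\subsection{Seeds without arrows}
By (F2), with the appropriate sign convention for $\mathbf b$, there are isomorphisms $HW^0(T)\cong\cT$ carrying the class $\varepsilon n$ to $\Lambda z^n$. Call them \emph{monomial}. Any two differ by a character $N\to\Lambda^\times$. For $c\in\Lambda^\times$, let $R_k(c)\subset\cT$ be generated by the $z^n$ with $\langle n,v_k\rangle\le0$ and the $z^n+cz^{n+e_k}$ with $\langle n,v_k\rangle=1$. Thus $R_k(1)=R_k$.

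\begin{lemma}\label{lem:isolated}
Suppose the quiver has no arrows, and fix a monomial isomorphism.
\begin{enumerate}
\item There are $c_k\in\Lambda^\times$ for which restriction identifies $HW^*(U_{(k)})$ with $R_k(c_k)$, and $HW^*(U)$ with $\bigcap_kR_k(c_k)$. The latter is a free $\Lambda$-module and a direct summand of $\cT$.
\item If $c_k=1$, then for a suitable monomial isomorphism $HW^0(T_k)\cong\cT_k$, restriction from $U_{(k)}$ to $T_k$ is the inclusion $R_k\subset\cT_k$.
\item $L$ is the only cocore of a Weinstein structure on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the coordinates of \eqref{eq:product}, with $t_l$ on the last factor. Admissibility gives
\[
\omega=\sum_k\delta_k\,d\log|w_k|\wedge d\arg x_k+\sum_kd(\phi_k-\delta_k\log|x_k|)\wedge d\arg w_k+\sum_ld\psi_l\wedge d\arg t_l,
\]
where $\phi_k,\psi_l$ are linear in $\log|w|$ and $\log|t|$. Replace $(x_k,y_k)$ by $(e^{-\phi_k/\delta_k}x_k,e^{\phi_k/\delta_k}y_k)$, and $|t_l|$ by $e^{\psi_l}$. This is a diffeomorphism because $W$ is nondegenerate. It commutes with conjugation and preserves $L$, the charts and all arguments. It turns $\omega$ into the sum of the forms $\delta_k\omega_S$ and the standard form on a cotangent bundle. This proves (3).

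The class $\mathbf b$ is a sum of classes from the factors $S$ and a class $\mathbf b'$ pulled back from the torus with coordinates $(\arg w,\arg t)$. Omit $\mathbf b'$ at first. The Floer algebras are then tensor products by (F4), and so are the restrictions to product charts, by their description in (F2). Lemma~\ref{lem:S} gives (1). It also shows that restriction to $T_k$ sends
\[
z^n\quad(\langle n,v_k\rangle=0)\qquad\text{and}\qquad z^n+c_kz^{n+e_k}\quad(\langle n,v_k\rangle=1)
\]
to unit multiples of $z'^{\,n}$.

The torus carrying $\mathbf b'$ is aspherical, and $L$ maps to a point of it. After rescaling generators, the $\mathbf b'$-weight of a curve therefore depends only on the classes of its chords in $H_1(U)$. So $\mathbf b'$ multiplies all products by a single $2$-cocycle on $H_1(U)$, and does not alter the restriction maps. The preceding statements persist. When $c_k=1$, the restriction to $T_k$ thus differs from \eqref{eq:qmut} by an $N$-graded automorphism of $\cT_k$, which gives (2).
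\end{proof}

\subsection{The algebra}
For any seed, Lemma~\ref{lem:isolated} applies to each $U_{(k)}$ and defines constants $c_k$. Call a monomial isomorphism \emph{adapted} if all $c_k=1$. Adapted isomorphisms exist because the $e_k$ extend to a basis. Two of them differ by a character which is trivial on the $e_k$, and so preserves $R(s)$. We prove the following by induction on recurrent seeds:
\begin{quote}
$(*)$\quad Under an adapted isomorphism, restriction to $T$ identifies $HW^*(U)$ with $R(s)$. This ring is flat over $\Lambda$, and $R(s)\otimes_\Lambda\K$ is a domain for every field $\K$ over $\Lambda$.
\end{quote}
Without arrows, this is Lemma~\ref{lem:isolated}(1).

Suppose $(*)$ holds for $s$, and let $s'$ be its mutation at $k$. Restriction to $T_k$ factors through $U_{(k)}$. By Lemmas~\ref{lem:isolated}(2) and~\ref{lem:alg}(3), it identifies $HW^*(U)$ with $R(s')$ under some monomial isomorphism. We check that this isomorphism is adapted. If $c_j$ are its constants for $s'$, then $R(s')\subset R_j(c_j)$. But $R(s')$ contains the binomial $X_j'$ of $s'$, which forces $c_j=1$.

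Suppose $(*)$ holds for $s_I$, $s_J$ and $s_{I\cup J}$, with $I,J$ separated. An isomorphism adapted to $s$ is adapted to all three. Comparing Theorem~\ref{thm:MV} with Lemma~\ref{lem:alg}(2) gives $HW^*(U)=R(s)$. As the kernel of a surjection of flat modules, $R(s)$ is flat, and the sequence of Lemma~\ref{lem:alg}(2) stays exact over $\K$. The domains $R_I\otimes\K$ and $R_J\otimes\K$ embed in their Ore localization $\cT\otimes\K$. Hence so does $R(s)\otimes\K$.

This proves $(*)$, and part (1) of the theorem.

\subsection{Generation}
Now work over $\K$. By flatness, $CW^*(L,L)$ has cohomology $R=R(s)\otimes_\Lambda\K$, concentrated in degree zero, and so is formal. By (F3), it suffices to show that $\OC:HH_r(R)\to SH^0(U)$ hits the unit. This statement does not refer to a particular seed. Without arrows, it follows from (F4) and Lemma~\ref{lem:isolated}(3).

Suppose it holds for $U_I$, $U_J$ and $U_{I\cup J}$. Let $O$ be one of these, with algebra $R_O$. By (F3), $SH^{-1}(O)=0$ and $SH^0(O)$ is the center of $R_O$. Since $R_O\subset\cT\otimes\K$, restriction $SH^0(O)\to SH^0(T)$ is injective by (F1). Theorem~\ref{thm:MV} now shows that
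\begin{equation}\label{eq:inj}
SH^0(U)\to SH^0(T)\quad\text{is injective.}
\end{equation}
By (F2) and (F3), the map $HH_r(R_O)\to HH_r(\cT\otimes\K)$ is injective, and some $\sigma_O$ maps to the class $\sigma_T=\OC^{-1}(1)$. So $\sigma_{U_I}$ and $\sigma_{U_J}$ have the same image in $HH_r(R_{U_{I\cup J}})$.

For a two-sided Ore localization, $HH_*(R,R_O)=HH_*(R_O)$. Lemma~\ref{lem:alg}(2) therefore gives an exact sequence
\[
HH_r(R)\to HH_r(R_{U_I})\oplus HH_r(R_{U_J})\to HH_r(R_{U_{I\cup J}}),
\]
and there is $\sigma\in HH_r(R)$ mapping to $\sigma_T$. By (F2), $\OC(\sigma)$ restricts to $\pm1$ on $T$. By \eqref{eq:inj}, it equals $\pm1$. \qed

\section{Proof of Corollary \ref{cor:lag}}\label{sec:cor}

Suppose $\beta|_K$ is torsion. Replacing $\beta$ by a multiple, we may assume it is zero. Specialize $\Lambda\to\C$ by $q^\gamma\mapsto2^{\gamma(\beta)}$. Then $K$ is an object of the $\Z/2$-graded twisted category, with self-Floer cohomology $H^*(K)\ne0$. Since $\OC$ hits the unit, the criterion of \cite{A10} gives $HW(L,K)\ne0$. This is a finite dimensional module over $R(s)\otimes\C$. We show that no such module exists.

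By Lemma~\ref{lem:alg}, a nonzero finite dimensional module has a nonzero localization to $R_I$ or to $R_J$. That localization is a quotient of the module, so is again finite dimensional. We thus reduce to a seed without arrows.

Its algebra contains elements $u^{\pm1},X,X'$ with
\[
XX'=1+\sq^{1/2}u,\qquad X'X=1+\sq^{-1/2}u,\qquad\sq=2^{\pm\delta_k}.
\]
Indeed, take $u=z^{e_k}$, $X=z^{-n}$ and $X'=z^n+z^{n+e_k}$, where $\langle n,v_k\rangle=1$. Here $k$ is an unfrozen index and $n$ pairs to zero with the other unfrozen $v_j$. If every index has been frozen, any $k$ will do.

On a finite dimensional module $V$, the operators $XX'$ and $X'X$ have the same characteristic polynomial. Hence $\det(\sq^{1/2}u)=\det(\sq^{-1/2}u)$. So $\sq^{\dim V}=1$, and $V=0$. \qed

\section{Examples}

\subsection{The pentagon}
Take $N=\Z^2$ with basis $e_1,e_2$, and $v_1=-e_2^*$, $v_2=e_1^*$. Then
\[
U=\{x_{i-1}x_{i+1}=1+x_i\}_{i\in\Z/5}\subset\C^5
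\]
is the complement of a pentagon of lines in the quintic del Pezzo surface. The sets $\{1\}$ and $\{2\}$ are separated, and $H^2(U;\Z)=\Z$. By Theorem~\ref{thm:main}, the twisted wrapped Floer cohomology of the positive locus is the quantum cluster algebra of type $A_2$, whose five cluster variables satisfy $X_{i-1}X_{i+1}=1+q^{1/2}X_i$.

\subsection{Braid varieties}
A quiver is \emph{sink-recurrent} if it has no arrows, or if after mutations it has a sink $k$, with set of neighbors $J$, such that freezing $\{k\}$ and freezing $J\cup\{k\}$ both leave sink-recurrent quivers. Such seeds are recurrent. Indeed, by induction, adding an isolated vertex preserves recurrence. This handles the case $J=\emptyset$. Otherwise $\{k\}$ and $J$ are separated, and freezing $J$ alone leaves $k$ isolated.

The braid varieties of a simple group $G$ are cluster varieties with sink-recurrent seeds of really full rank \cite{GLS}. They include the open Richardson and open positroid varieties. The matrix $(-b_{kj})$ is the mutable exchange matrix of the corresponding braid variety of the Langlands dual group \cite{CGGLSS}. So for every $B$-field as above, the wrapped Fukaya category of a braid variety is the category of perfect modules over a quantum cluster algebra of the Langlands dual type.

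\begin{thebibliography}{99}
\bibitem{A10} M. Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES 112 (2010).
\bibitem{A11} M. Abouzaid, \emph{A cotangent fibre generates the Fukaya category}, Adv. Math. 228 (2011).
\bibitem{AS} M. Abouzaid, P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).
\bibitem{ASy} M. Abouzaid, Z. Sylvan, \emph{Homological mirror symmetry for local SYZ singularities}, arXiv:2107.05068.
\bibitem{BFZ} A. Berenstein, S. Fomin, A. Zelevinsky, \emph{Cluster algebras III}, Duke Math. J. 126 (2005).
\bibitem{BZ} A. Berenstein, A. Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. 195 (2005).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{CGGLSS} R. Casals, E. Gorsky, M. Gorsky, I. Le, L. Shen, J. Simental, \emph{Cluster structures on braid varieties}, arXiv:2207.11607.
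\bibitem{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, R. Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, arXiv:1712.09126.
\bibitem{EG} Y. Eliashberg, M. Gromov, \emph{Convex symplectic manifolds}, Proc. Sympos. Pure Math. 52 (1991).
\bibitem{EL} T. Etg\"u, Y. Lekili, \emph{Fukaya categories of plumbings and multiplicative preprojective algebras}, Quantum Topol. 10 (2019).
\bibitem{GLS} P. Galashin, T. Lam, M. Sherman-Bennett, \emph{Braid variety cluster structures, II: general type}, Invent. Math. 243.
\bibitem{GL} B. Gammage, I. Le, \emph{Mirror symmetry for truncated cluster varieties}, SIGMA 18 (2022).
\bibitem{Gan} S. Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.
\bibitem{GPS} S. Ganatra, J. Pardon, V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).
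\bibitem{GV} Y. Groman, U. Varolgunes, \emph{Locality of relative symplectic cohomology for complete embeddings}, arXiv:2110.08891.
\bibitem{Hl} J. Hlavinka, \emph{Functorial homological mirror symmetry for acyclic cluster varieties}, arXiv:2611.12751.
\bibitem{HS1} M. Hu, V. Shende, \emph{Symplectomorphism invariance of the wrapped Fukaya category}, arXiv:2610.37808.
\bibitem{HS2} M. Hu, V. Shende, \emph{Sinks and mirrors}, arXiv:2611.11660.
\bibitem{KS} M. Kontsevich, Y. Soibelman, \emph{Holomorphic Floer theory I}, arXiv:2402.07343.
\bibitem{LS} T. Lam, D. Speyer, \emph{Cohomology of cluster varieties, I: locally acyclic case}, Algebra Number Theory 16 (2022).
\bibitem{Mu} G. Muller, \emph{Locally acyclic cluster algebras}, Adv. Math. 233 (2013).
\bibitem{Pa} J. Pascaleff, \emph{Examples of homological mirror symmetry via Zariski descent}, arXiv:2611.14310.
\bibitem{Br} \emph{Representations of quantum cluster algebras via branes and mirror symmetry}, arXiv:2612.09443.
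\bibitem{Ri} A. Ritter, \emph{Topological quantum field theory structure on symplectic cohomology}, J. Topol. 6 (2013).
\bibitem{Va} U. Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Geom. Topol. 25 (2021).
\bibitem{Va2} U. Varolgunes, \emph{Homological mirror symmetry for affine log Calabi--Yau surfaces}, arXiv:2608.13779.
\bibitem{Vi} C. Viterbo, \emph{Functors and computations in Floer homology with applications, I}, Geom. Funct. Anal. 9 (1999).
\end{thebibliography}

\end{document}
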